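\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dchi}{\,\mathrm{d}\chi}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{Real Algebraic Surfaces with Large Euler Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1949, I.~Petrovsky and O.~Oleinik proved that the real part of a nonsingular surface of degree $d$ in projective space has Euler characteristic at most $\frac23d^3+O(d^2)$. Whether the constant $\frac23$ is optimal is an open question. Surfaces with Euler characteristic asymptotic to $\frac12d^3$ were constructed by O.~Viro in 1979. We raise this lower bound to $\frac58d^3$, which closes three quarters of the gap. The surfaces are obtained by iterating double covers. First, we show that the genus of a plane section can be used to change the sign of a polynomial many times at a bounded cost in degree. Then, we build the double covers so that many of their saddle points are removed at the following step.
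\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Topology of real surfaces of given degree}

Let $X$ be a nonsingular surface of degree $d$ in $\CC P^3$ given by a real equation, and let $\RR X\subset\RR P^3$ be its real part. The first part of Hilbert's sixteenth problem asks for the possible topologies of $\RR X$. One of the oldest general restrictions is due to I.~Petrovsky and O.~Oleinik \cite{PO}. It extends the inequalities of Petrovsky for plane curves \cite{Pet} and reads
\begin{equation}\label{eq PO}
2-h^{1,1}(X)\leqslant\chi(\RR X)\leqslant h^{1,1}(X)=\frac{2d^3-6d^2+7d}{3}.
\end{equation}
The Smith--Thom inequality gives a second restriction: the sum of the Betti numbers $b_i$ of $\RR X$ with coefficients in $\ZZ/2\ZZ$ is at most $d^3-4d^2+6d$. Together, they yield
$$b_0\leqslant\tfrac{5}{12}d^3+O(d^2)\quad\text{ and }\quad b_1\leqslant\tfrac56d^3+O(d^2).$$
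We refer to the survey \cite{DK} for these restrictions and their history.

The sharpness of \eqref{eq PO} is a classical question. V.~Arnold \cite{Arn} related the inequality to an estimate for the index of a vector field, and A.~Khovanskii \cite{Kho} proved that the estimates for polynomial vector fields are sharp. However, the vector fields that come from surfaces are gradients, and his examples do not provide surfaces.

The two sides of \eqref{eq PO} behave differently. O.~Viro \cite{Vir79} showed that the left one is attained in arbitrarily large degree. For the right one, he constructed in each even degree a surface made of $\frac14(d^3-2d^2+4)$ spheres, whose Euler characteristic is thus asymptotic to $\frac12d^3$.

Later works were concerned with the individual Betti numbers. F.~Bihan \cite{Bih} gave a recursive construction that turns plane curves with many even ovals into surfaces with many components. Using the curves of E.~Brugall\'e \cite{Bru}, which are asymptotically optimal, it yields surfaces with $b_0\geqslant\frac38d^3-o(d^3)$. Through the Smith--Thom inequality, this again gives $\chi\geqslant\frac12d^3-o(d^3)$. To our knowledge, no constant larger than $\frac12$ has been obtained for the right side of \eqref{eq PO}.

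\subsection{Iterated double covers}

If $f$ and $g$ are real forms of degrees $k$ and $2k$, the surface $X=\{f^2=\varepsilon g\}$ is, for small $\varepsilon>0$, a perturbation of the double cover of $Y=\{f=0\}$ branched along $g=0$. Its Euler characteristic is
$$\chi(\RR X)=\chi(\RR Y)+\int_{\RR Y}\sgn g\dchi .$$
Following Bihan \cite{Bih}, we iterate this operation. We also borrow from his work the idea of placing the branch curve in a region where $\RR Y$ has many sheets over a plane, so that a single plane curve is repeated on all the sheets. The inequalities of Petrovsky limit what a plane curve can contribute in this way, and with optimal plane curves the recursion leads to the constant $\frac12$. We add two ingredients in order to go further.

The first one is a way to change signs cheaply. If $P$ and $Q$ are real polynomials of degree $k$, there is a real curve of bidegree $(k,k)$ which has $k$ real sheets over the $z$-axis away from the roots of $PQ$, and on these sheets the coordinate $y$ has the sign of $-P(z)Q(z)$. On a cylinder over this curve, the polynomial $yG(x,z)$ therefore behaves like $-P(z)Q(z)G(x,z)$, whose degree is much larger. We use it to make almost all the tangencies of the curve $G=0$ with the lines $z=\mathrm{const}$ count positively. This is impossible in the plane.

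The second one uses the critical points of a coordinate function. We arrange that many of them are real on $X$, and that many saddle points lie between few pairs of parallel planes. The next double cover is branched along these planes, so that the saddle points disappear from the real part while the extrema are doubled. For this reason, the induction is carried out on a weighted Euler characteristic, defined in Section \ref{section statement}.

\subsection{Surfaces with large Euler characteristic}

Our main result is the following.

\begin{theom}[\ref{theorem main}]
There is a constant $C$ such that for every $d\geqslant1$, there exists a nonsingular real surface $X$ of degree $d$ in $\CC P^3$ with
$$\chi(\RR X)\geqslant\tfrac58\,d^3-Cd^{5/2}.$$
\end{theom}

In particular, $\RR X$ has at least $\frac5{16}d^3-O(d^{5/2})$ spherical components. We do not reach the constant $\frac23$: the asymptotic sharpness of the right side of \eqref{eq PO} remains open, the gap being reduced from $\frac16$ to $\frac1{24}$. Nor does the theorem improve the bound $\frac38$ for the total number of components.

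The proof is divided as follows. Section \ref{section euler} collects what we need about integration with respect to the Euler characteristic. Section \ref{section curves} contains the explicit constructions, which involve only one or two variables. In Section \ref{section statement} we introduce the weighted extremal problem and state the results. Section \ref{section gluing} proves a gluing theorem that allows one to add up the contributions of several branch curves. In Section \ref{section proof} we assemble the pieces, solve the recursion in $(\CC P^1)^3$, and pass to $\CC P^3$ by patchworking.

\section{Euler integrals on real surfaces}\label{section euler}

\subsection{Integration with respect to the Euler characteristic}

We denote by $\chi$ the additive Euler characteristic of semialgebraic sets, for which an open cell of dimension $i$ has value $(-1)^i$. It is the usual one on compact sets. If $w$ is a semialgebraic function taking finitely many values, its integral is $\int w\dchi=\sum_c c\,\chi(w^{-1}(c))$. This integral satisfies the Fubini theorem for semialgebraic maps \cite{Vir88,Sch}: one may integrate first along the fibers, and then over the base. We put $\sgn0=0$.

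\begin{lem}\label{lemma curve}
Let $K$ be a compact semialgebraic $1$-manifold without boundary, and let $p$ be a continuous semialgebraic function on $K$ with finitely many zeros. Then $\int_K\sgn p\dchi$ is a sum over the zeros of $p$. A zero contributes $+1$ if $p\leqslant0$ near it, $-1$ if $p\geqslant0$ near it, and $0$ if $p$ changes sign.
\end{lem}

\begin{proof}
A circle without zeros contributes $0$, and an open arc between two zeros contributes $-\sgn p$. Share the contribution of each arc equally between its two ends.
\end{proof}

In particular, the integral vanishes if $p$ is smooth and has only simple zeros.

\subsection{Forms and transverse pairs}

Until the last subsection of the paper, we work in $(\CC P^1)^3$ with affine coordinates $x,y,z$. A \emph{form} of degree $(a,b,c)$ is a real polynomial of degrees at most $a,b,c$ in $x,y,z$, seen as a section of $\mathcal O(a,b,c)$. We write \emph{cubical degree $n$} for $(n,n,n)$.

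A form $g$ is \emph{even} if $a,b,c$ are even. We then identify it with the smooth function
$$g\,(1+x^2)^{-a/2}(1+y^2)^{-b/2}(1+z^2)^{-c/2}$$
on $(\RR P^1)^3$. Multiplying $g$ by $1+x^2$, $1+y^2$ or $1+z^2$ raises its degree without changing this function, and we do so freely. Constant functions are forms of every even degree. The polynomial $y$, seen as a form of degree $(0,2,0)$, vanishes simply at $y=0$ and at $y=\infty$.

A surface $S=\{f=0\}$ is called \emph{smooth} if the differential of the form $f$ does not vanish on $\RR S$, and \emph{nonsingular} if the same holds at the complex points. For even forms $g$ and $h$, we set
$$\br{g}_S=\int_{\RR S}\sgn g\dchi
\quad\text{ and }\quad
J_S(g,h)=\br g_S+\br{gh}_S=\int_{\RR S}(1+\sgn h)\sgn g\dchi.$$
Thus $\br1_S=\chi(\RR S)$ and $J_S(g,1)=2\br g_S$. For an even form in one or two variables, $\br g$ without an index is the integral of $\sgn g$ over $\RR P^1$ or $(\RR P^1)^2$.

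\begin{defi}
Let $S$ be smooth. An even form is \emph{transverse} on $S$ if $0$ is a regular value of its restriction to $\RR S$. A pair $(g,h)$ is \emph{transverse} if both forms are transverse and their zero sets meet transversally in $\RR S$.
\end{defi}

If $(g,h)$ is transverse, a small perturbation of $S$, $g$ and $h$ does not change the topology of $\RR S$ together with the two zero sets. Hence, it does not change the above integrals.

\begin{lem}\label{lemma regular}
Let $h$ be transverse on a smooth surface $S$, and let $g$ be any even form. There is a form $g'$ of the same degree such that $(g',h)$ is transverse and $J_S(g',h)\geqslant J_S(g,h)$.
\end{lem}

\begin{proof}
The restrictions of $g$ to $\RR S$ and to $\RR S\cap\{h=0\}$ have finitely many critical values. Choose $\varepsilon>0$ such that none of them lies in $[-\varepsilon,\varepsilon]\setminus\{0\}$. Both pairs $(g\pm\varepsilon,h)$ are transverse. For $0<|s|\leqslant\varepsilon$, the level $\{g=s\}$ is a union of circles on which $h$ has simple zeros, so that $1+\sgn h$ has integral $0$ on it. The function
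$$s\longmapsto\sgn(s+\varepsilon)+\sgn(s-\varepsilon)-2\sgn s$$
vanishes at all other values of $s$. By the Fubini theorem,
$$J_S(g+\varepsilon,h)+J_S(g-\varepsilon,h)=2J_S(g,h),$$
and one of the two forms $g\pm\varepsilon$ is suitable.
\end{proof}

\subsection{Double covers}

\begin{lem}\label{lemma double}
Let $S=\{f=0\}$ be a smooth surface of cubical degree $n$, let $h$ be transverse on $S$, and let $g$ be a form of cubical degree $2n$. There exists a nonsingular real surface $X$ of cubical degree $2n$, on which $h$ is transverse, such that
$$\chi(\RR X)+\br h_X\geqslant\chi(\RR S)+\br h_S+J_S(g,h).$$
\end{lem}

\begin{proof}
By Lemma \ref{lemma regular}, we can assume that $(g,h)$ is transverse. Let $w$ be the tautological coordinate on the total space of the real line bundle $\mathcal O(n,n,n)$ over $(\RR P^1)^3$, and consider the compact sets
$$W_\tau=\{w^2=g,\ f=\tau w\}.$$
Since $g$ is transverse on $S$, the two equations have independent differentials along $W_0$. The projection $W_0\to\RR S$ is a local diffeomorphism where $w\neq0$. Where $w=0$, the image of its differential is the tangent line to the curve $g=0$. Therefore, $0$ is a regular value of $h$ on $W_0$. The fibers of the projection have $1+\sgn g$ points, whence
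$$\int_{W_0}(1+\sgn h)\dchi=\chi(\RR S)+\br h_S+J_S(g,h).$$
For small $\tau\neq0$, the surface $W_\tau$ has the same properties and the same integral. It projects diffeomorphically onto the real part of the smooth surface $\{f^2=\tau^2g\}$. A small generic perturbation of the latter is nonsingular.
\end{proof}

\subsection{Raising the degree}

We shall need to modify a surface near the boundary of the torus $(\CC^*)^3$. The next lemma says that this has a negligible cost. Put $N(k)=k(6k^2-8k+4)$.

\begin{lem}\label{lemma raise}
Let $h(z)\neq0$ be an even form in one variable, and let $Y_0=\{f_0=0\}$ be a generic real surface of cubical degree $k\geqslant1$. Let $k'\geqslant k$, and let $M$ be a monomial of degree at most $k'-k$ in each variable. If $Y=\{f=0\}$ is a generic real surface of cubical degree $k'$ with $f$ close enough to $Mf_0$, then
$$\big|\chi(\RR Y)+\br h_Y-\chi(\RR Y_0)-\br h_{Y_0}\big|\leqslant2\big(N(k')-N(k)\big).$$
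\end{lem}

\begin{proof}
The discriminant of curves of bidegree $(k,k)$ is a hypersurface of degree $6k^2-8k+4$, see \cite{GKZ}. The sections of $Y_0$ by the planes $z=\mathrm{const}$ form a generic family of degree $k$ of such curves. Hence, the function $z$ has exactly $N(k)$ complex critical points on $Y_0$. By genericity, they are nondegenerate, they lie in $(\CC^*)^3$, and $h$ does not vanish at them. Similarly, $z$ has $N(k')$ nondegenerate critical points on $Y$.

The Euler characteristic of a level of a Morse function on a closed surface is the number of extrema minus the number of saddle points on this level. By the Fubini theorem,
$$\chi(\RR Y)+\br h_Y=\sum_p\pm\big(1+\sgn h(p)\big),$$
where $p$ runs over the real critical points, with sign $+$ for an extremum and $-$ for a saddle point. The same formula holds for $Y_0$. Each critical point of $Y_0$ deforms to a unique critical point of $Y$. A non-real one stays non-real, and a real one stays real with the same contribution. The other $N(k')-N(k)$ points contribute at most $2$ each in absolute value.
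\end{proof}

\section{Signs on real curves}\label{section curves}

\subsection{Rational functions with real fibers}

Let $c_0,\dots,c_n$ be nonzero real numbers, and consider the polynomial $\sum_jc_jt^{j^2}u^j$ for a small $t>0$. At $u=\pm t^{-2j}$, the term of index $i$ has absolute value $|c_i|t^{(i-j)^2-j^2}$, so that the term of index $j$ dominates the sum of the others. The intermediate value theorem gives the following standard fact.

\begin{lem}\label{lemma roots}
For $t$ small enough, the polynomial $\sum_{j=0}^nc_jt^{j^2}u^j$ has $n$ simple real roots, whose signs are $-\sgn(c_jc_{j+1})$ for $0\leqslant j<n$. The bound on $t$ is uniform when the $c_j$ stay in a compact subset of $\RR^*$.
\end{lem}

For an even integer $n\geqslant2$, we put
$$U_n(u)=\sum_{\substack{0\leqslant j\leqslant n\\ j\text{ even}}}t^{j^2}u^j,\qquad
V_n(u)=\sum_{\substack{0\leqslant j\leqslant n\\ j\text{ odd}}}t^{j^2}u^j,\qquad
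\varphi_n=\frac{V_n}{U_n}.$$
As a form of degree $n$, $U_n$ is positive on $\RR P^1$. The function $\varphi_n:\RR P^1\to\RR$ is odd and has the sign of $u$. Its only real zeros are $0$ and $\infty$, and they are simple.

\begin{lem}\label{lemma phi}
Let $L>1$. For $t$ small enough, the following holds.
\begin{enumerate}
\item[(i)] If $L^{-1}\leqslant|c|\leqslant L$, the equation $\varphi_n=c$ has $n$ simple real solutions, all of the sign of $c$.
\item[(ii)] All the critical points of $\varphi_n$ are simple and lie in $\RR^*$. The positive ones are $\frac n2$ local maxima with values larger than $L$, and $\frac n2-1$ local minima with values in $(0,L^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
The first point is Lemma \ref{lemma roots} applied to $V_n-cU_n$. When $t$ goes to $0$, the value $\varphi_n(t^{-2j})$ tends to $0$ for even $j$ and to $+\infty$ for odd $j$, where $0\leqslant j\leqslant n$. This yields the announced $n-1$ positive critical points, and their opposites are also critical. As $\varphi_n$ has degree $n$, it has only $2n-2$ critical points counted with multiplicity.
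\end{proof}

Composing with a function whose critical values are concentrated at a few places is a classical device, used for instance by S.~Chmutov \cite{Chm} with Chebyshev polynomials. The functions $\varphi_n$ play this role here.

\subsection{A pencil of polynomials}

In the rest of this section, $k\geqslant4$ is an even integer. We consider the quadratic rational function
$$R(\lambda)=\frac{2(\lambda-1)(\lambda-2)}{(\lambda-3)(\lambda-4)}.$$
Its derivative has the sign of $\frac34-(\lambda-\frac52)^2$. Thus, $R$ has a local minimum at $\lambda_-=\frac{5-\sqrt3}2\in(1,2)$ and a local maximum at $\lambda_+=\frac{5+\sqrt3}2\in(3,4)$. The critical values are $-14\pm8\sqrt3$, and both are negative. Moreover, $R$ is decreasing near $0$ and near $\pm\infty$, with $R(0)=\frac13$ and $R(\infty)=2$. On $(2,3)$ it increases from $0$ to $+\infty$, and we define $2<\alpha<\beta<3$ by $R(\alpha)=\frac12$ and $R(\beta)=3$.

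Let $0<\delta<\frac1{100}$. We take $\lambda=\varphi_k(x)$ as in Lemma \ref{lemma phi}, with $L>4$ so large that $R$ is within $\delta$ of $\frac13$ for $|\lambda|\leqslant L^{-1}$, and within $\delta$ of $2$ for $|\lambda|\geqslant L$. We set
\begin{align*}
A(x)&=x\,U_k(x)^2(\lambda-3)(\lambda-4),\\
B(x)&=2x\,U_k(x)^2(\lambda-1)(\lambda-2),\\
h_k(x)&=U_k(x)^2(\lambda-\alpha)(\lambda-\beta).
\end{align*}
The factor $x$ is seen as a form of degree $2$, so that $A$ and $B$ are forms of degree $2k+2$. The polynomial $h_k$ has degree $2k$, a positive leading coefficient, and $2k$ simple real roots. For $c\in\RR$, let
$$m(c)=\br{cA-B}\quad\text{ and }\quad m'(c)=\br{(cA-B)h_k}.$$
By Lemma \ref{lemma curve}, these numbers are sums of contributions of multiple real roots.

\begin{lem}\label{lemma table}
When $c$ runs over $\RR$, the contributions to $m$ are given by the rows \textup{I} to \textup{IV} of the following table, and the contributions to $m'$ are given by all six rows.
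$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|c|c|c}
&\text{position of the root}&\text{number}&c&\text{contribution}\\ \hline
\mathrm{I}&\lambda=\lambda_\pm&2k&-14\mp8\sqrt3&+1\\
\mathrm{II}&\lambda'=0,\ |\lambda|>L&k&|c-2|<\delta&+1\\
\mathrm{III}&\lambda'=0,\ |\lambda|<L^{-1}&k-2&|c-\frac13|<\delta&-1\\
\mathrm{IV}&x=0,\ \infty&2&\frac13&\pm1\\ \hline
\mathrm{V}&\lambda=\alpha&k&\frac12&-1\\
\mathrm{VI}&\lambda=\beta&k&3&+1
\end{array}$$
\end{lem}

\begin{proof}
The only common real zeros of $A$ and $B$ are $0$ and $\infty$, where $\lambda$ vanishes simply. They are simple roots of $cA-B$ if $c\neq\frac13$, and double roots if $c=\frac13$. This is row IV.

At any other real root, we have $A\neq0$ and $cA-B=A\,(c-R\circ\lambda)$. The root is multiple if and only if it is a critical point of $R\circ\lambda$. By Lemma \ref{lemma phi}, these critical points are those of the rows I to III, and they are simple. The contribution is $\sgn A$ at a local minimum of $R\circ\lambda$, and $-\sgn A$ at a local maximum.
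\begin{itemize}
\item In row I we have $x>0$. At $\lambda=\lambda_-$, we have a local minimum and $A>0$. At $\lambda=\lambda_+$, we have a local maximum and $A<0$.
\item In the rows II and III, $A$ has the sign of $x$ and $R$ is decreasing. For $x>0$, a point of row II is a local maximum of $\lambda$, hence a local minimum of $R\circ\lambda$, while a point of row III is a local maximum of $R\circ\lambda$. For $x<0$, both the type of the extremum and the sign of $A$ are reversed.
\end{itemize}
The form $h_k$ is positive at all the points of the rows I to IV, so that they contribute to $m'$ in the same way. The other multiple roots of $(cA-B)h_k$ are the common roots of the two factors, and $A>0$ at these points. Near $\lambda=\alpha$, both $\frac12-R(\lambda)$ and $h_k$ have the sign of $\alpha-\lambda$. Near $\lambda=\beta$, the functions $3-R(\lambda)$ and $h_k$ have opposite signs. This gives the rows V and VI.
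\end{proof}

Let $\sigma(c)=\sgn\big(c(c-1)\big)$. In every row but IV, the contribution is equal to $\sigma(c)$. Therefore,
\begin{equation}\label{eq sums}
\sum_c\sigma(c)m(c)\geqslant4k-4\quad\text{ and }\quad\sum_c\sigma(c)m'(c)\geqslant6k-4.
\end{equation}

\subsection{Two plane curves}\label{subsection plane}

Let $b=2k-2$. We choose the parameters in the following order. We first fix $\varphi=\varphi_b=V_b/U_b$ as in Lemma \ref{lemma phi}, with $L=100$. As $\varphi$ has exactly two real zeros, both simple, there is $0<\delta<\frac1{100}$ such that every value in $(-\delta,\delta)$ has exactly two preimages in $\RR P^1$. We then take $A$, $B$ and $h_k$ as above for this $\delta$, and we define two forms of bidegree $(2k+2,2k-2)$:
\begin{align*}
G(x,z)&=U_b(z)\big(\varphi(z)A(x)-B(x)\big),\\
G^\flat(x,z)&=U_b(z)\big((\varphi(z)+\tfrac13)A(x)-B(x)\big).
\end{align*}

\begin{lem}\label{lemma plane}
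One has $\br{G^\flat}\geqslant6k^2-8k$.
\end{lem}

\begin{proof}
By the Fubini theorem, $\br{G^\flat}=\sum_zm\big(\varphi(z)+\frac13\big)$. For the $3k$ roots of the rows I and II, the value $c-\frac13$ has $b$ real preimages under $\varphi$. For the $k$ roots of the rows III and IV, it has only two. The sum is thus at least $3kb-2k$.
\end{proof}

\begin{rem}
Up to lower order terms, this is the extremal value in the Petrovsky inequality for this bidegree. Curves of this kind are classical \cite{Pet}, and we gave an equation only to keep the proof self-contained.
\end{rem}

\subsection{Curves carrying prescribed signs}

Let $Z$ be the finite set of points $z\in\RR P^1$ such that $\varphi(z)$ is one of the values $c$ that occur in Lemma \ref{lemma table}. Each of these values has $b$ preimages, all in $\RR^*$, and none of them is $0$ or $1$. We define $s:Z\to\{\pm1\}$ by $s(z)=\sigma(\varphi(z))$. The function $\varphi(\varphi-1)$ has $b+1$ zeros in $\RR$, so that $s$ has at most $2k-1$ sign changes along $Z$.

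\begin{lem}\label{lemma H}
There exist a real polynomial $H(y,z)$ of bidegree $(k,k)$ and $y_0\in\RR^*$ such that:
\begin{enumerate}
\item[(i)] for each $z\in Z$, the polynomial $H(\cdot,z)$ has $k$ simple real roots, all of sign $s(z)$;
\item[(ii)] the polynomial $H(y_0,\cdot)$ has $k$ simple real roots.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $2k$ distinct real numbers: one between any two consecutive points of $Z$ where $s$ changes sign, and the others to the right of $Z$. Splitting them into two halves, we get polynomials $P$ and $Q$ of degree $k$ with simple real roots such that $\sgn(-PQ)=s$ on $Z$. Put
$$H(y,z)=P(z)U_k(y)+Q(z)V_k(y),$$
with a new small parameter $t$. Lemma \ref{lemma roots} gives the first point. Since $H(0,z)=P(z)$, the second one holds for any small $y_0\neq0$.
\end{proof}

\section{Extremal problems}\label{section statement}

\subsection{A weighted Euler characteristic}

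\begin{defi}
Let $E(n)$ be the largest value of $\chi(\RR Y)+\br h_Y$, where $Y$ is a nonsingular real surface of cubical degree $n$, and $h$ is a form of degree $2n$ in one of the three variables, which is transverse on $Y$ and whose real roots are simple.
\end{defi}

In other words, $E(n)$ is twice the largest Euler characteristic of the part of $\RR Y$ that remains after removing at most $n$ parallel slabs. It is finite by the proof of Lemma \ref{lemma raise}. By symmetry, the choice of the variable does not matter, and by transversality the maximum is attained by a generic surface $Y$. Lemma \ref{lemma raise} also gives
\begin{equation}\label{eq monotone}
E(n+1)\geqslant E(n)-O(n^2).
\end{equation}
Here and below, all the implied constants are absolute.

\subsection{Statement of the results}

\begin{theo}\label{theorem cube}
One has $E(n)\geqslant8n^3-O(n^2)$. Moreover, for every $n\geqslant1$ there is a nonsingular real surface $X\subset(\CC P^1)^3$ of cubical degree $n$ with
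$$\chi(\RR X)\geqslant\tfrac{15}4\,n^3-O(n^2).$$
\end{theo}

\begin{theo}\label{theorem main}
There is a constant $C$ such that for every $d\geqslant1$, there exists a nonsingular real surface $X$ of degree $d$ in $\CC P^3$ with
$$\chi(\RR X)\geqslant\tfrac58\,d^3-Cd^{5/2}.$$
\end{theo}

\begin{coro}
There are nonsingular real surfaces of degree $d$ in $\CC P^3$ whose real part contains at least $\frac5{16}d^3-O(d^{5/2})$ spheres.
\end{coro}

\begin{proof}
A component with positive Euler characteristic is a sphere or a projective plane, and a closed surface embedded in $\RR P^3$ has at most one non-orientable component.
\end{proof}

\section{A gluing theorem for branch curves}\label{section gluing}

Let $S=\{f=0\}$ be a smooth surface, and assume that the plane $x=0$ is transverse to $\RR S$. We denote by $\Gamma$ the section of $S$ by this plane, and by
$$C=\{f(0,y,z)=0\}=\CC P^1\times\Gamma$$
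the \emph{cylinder} over it, which is again a smooth surface. A thin neighborhood of $\RR\Gamma$ in $\RR S$, once stretched in the direction of $x$, is close to an arbitrarily large part of $\RR C$. This allows one to insert in $S$ any curve drawn on $C$.

\begin{theo}\label{theorem gluing}
Let $h_0(y,z)$ be an even form which is transverse on $S$ and has simple zeros on $\RR\Gamma$. Let $h_1(x)$ be a polynomial of even degree, with positive leading coefficient and simple real roots. Assume that $h_0=1$ or $h_1=1$. Let $g_0$ and $g_1$ be even forms of degrees $(a_0,b,c)$ and $(a_1,b,c)$.

Then, for every small enough $\eta>0$, the form $h=h_0\cdot h_1(x/\eta)$ is transverse on $S$, and there is a form $g$ of degree $(a_0+a_1+6,b,c)$ such that
$$J_S(g,h)\geqslant J_S(g_0,h_0)+J_C(g_1,h_0h_1).$$
\end{theo}

\begin{proof}
The planes $x=\mathrm{const}$ close to $x=0$ are transverse to $\RR S$, which proves the first claim. We denote by $\xi$ the first coordinate on $C$.

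By Lemma \ref{lemma regular}, we can assume that $(g_0,h_0)$ is transverse on $S$ and that $(g_1,h_0h_1)$ is transverse on $C$. Adding small generic constants to $g_0$ and $g_1$, we can also assume that $g_0$ on the slice $\RR S\cap\{x=0\}$, and $g_1$ on the slice $\RR C\cap\{\xi=\infty\}$, have simple zeros distinct from those of $h_0$.

Choose $r>0$ small and $\rho>0$ large, such that the same holds on all the slices with $|x|\leqslant r$ and $|\xi|\geqslant\rho$ respectively, and such that $h_1>0$ for $|\xi|\geqslant\rho$. By Lemma \ref{lemma curve}, these slices contribute nothing to the integrals. Hence,
\begin{align*}
J_0:=J_S(g_0,h_0)&=\int_{\RR S\cap\{|x|\geqslant r\}}(1+\sgn h_0)\sgn g_0\dchi,\\
J_1:=J_C(g_1,h_0h_1)&=\int_{\RR C\cap\{|\xi|\leqslant\rho\}}(1+\sgn h_0h_1)\sgn g_1\dchi.
\end{align*}
Consider the form of degree $(a_0+a_1+2,b,c)$
$$g^\eta=x^{a_1+2}g_0(x,y,z)+\eta^{a_1+1}g_1(x/\eta,y,z).$$
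We cut $\RR S$ into three parts and integrate $(1+\sgn h)\sgn g^\eta$ over each of them.
\begin{itemize}
\item The coefficients of the second term of $g^\eta$ are $O(\eta)$. On $\{|x|\geqslant r\}$, the function $g^\eta$ thus converges with its derivatives to a positive multiple of $g_0$, and $\sgn h=\sgn h_0$ for small $\eta$. By transversality, including along the boundary, the integral over this part is $J_0$.
\item On $\{|x|\leqslant\rho\eta\}$, put $x=\eta\xi$. The equation $f(\eta\xi,y,z)$ converges to the equation of $C$, we have $h=h_0h_1(\xi)$, and
$$\eta^{-a_1-1}g^\eta=g_1(\xi,y,z)+\eta\,\xi^{a_1+2}g_0(\eta\xi,y,z)$$
converges to $g_1$. For the same reason, the integral over this part is $J_1$.
\item Let $J'$ be the integral over the remaining part $\{\rho\eta<|x|<r\}$.
\end{itemize}
We do not need to compute $J'$. The form $q=(x^2-r^2)(x^2-\rho^2\eta^2)$ is negative exactly on the third part, and it vanishes on four slices which contribute nothing. Therefore,
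$$J_S(g^\eta,h)=J_0+J_1+J'\quad\text{ and }\quad J_S(qg^\eta,h)=J_0+J_1-J'.$$
One of the forms $(1+x^2)^2g^\eta$ and $qg^\eta$ satisfies the required inequality.
\end{proof}

The theorem applies to any transverse plane on which one of the coordinates is constant, after a permutation and a translation of the coordinates. For $h_0=h_1=1$, its conclusion reads $\br g_S\geqslant\br{g_0}_S+\br{g_1}_C$.

\section{Proof of Theorem \ref{theorem main}}\label{section proof}

We start from a surface that realizes $E(k)$ and provide it with two special plane sections. We then compute the contributions of the two cylinders over these sections, and add them up using Theorem \ref{theorem gluing}.

\subsection{Local contributions}

\subsubsection{Choice of the surface}

Let $k\geqslant4$ be even. Let $Y_0=\{f_0=0\}$ be a generic surface of cubical degree $k$ and $p(z)$ a form of degree $2k$ such that $\chi(\RR Y_0)+\br p_{Y_0}=E(k)$. With $H$ given by Lemma \ref{lemma H} and a small $\varepsilon>0$, consider the polynomial
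$$xy\,f_0(x,y,z)+\varepsilon\big(yH(y,z)+xH(x,z)\big).$$
Let $f$ be a generic and much smaller perturbation of it among the forms of cubical degree $k+5$, and let $Y=\{f=0\}$. By Lemma \ref{lemma raise},
\begin{equation}\label{eq Y}
\chi(\RR Y)+\br p_Y\geqslant E(k)-O(k^2).
\end{equation}
The planes $x=0$ and $y=0$ are transverse to $Y$. We denote by $\Gamma_x$ and $\Gamma_y$ the corresponding sections, and by $C_x$ and $C_y$ the cylinders over them. The equation of $\Gamma_x$ is close to $\varepsilon yH(y,z)$, and that of $\Gamma_y$ is close to $\varepsilon xH(x,z)$. Since simple real roots persist under perturbation, and since $f$ is generic, we have the following properties.
\begin{enumerate}
\item[(a)] Over each $z\in Z$, the curve $\RR\Gamma_x$ has at most $k+5$ points, and $\sgn y=s(z)$ at $k$ of them at least. The same holds for $\RR\Gamma_y$ and $\sgn x$.
\item[(b)] The lines $y=0$ and $y=y_0$ are transverse to $\RR\Gamma_x$, and the second one meets it in at least $k$ points.
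\end{enumerate}

\subsubsection{Twisted plane curves}

\begin{prop}\label{prop twisted}
The form $g=yG(x,z)$, of degree $(2k+2,2,2k-2)$, satisfies
$$\br g_{C_x}\geqslant8k^3-O(k^2)\quad\text{ and }\quad\br{g\,h_k(x)}_{C_x}\geqslant12k^3-O(k^2).$$
The same inequalities hold on $C_y$ for the forms $xG(y,z)$ and $h_k(y)$.
\end{prop}

\begin{proof}
We integrate first along the fibers of the projection $\RR C_x\to\RR\Gamma_x$. The integral of $\sgn g$ over the fiber of the point $(y,z)$ is $\sgn(y)\,m(\varphi(z))$, which vanishes unless $z\in Z$. Thus,
$$\br g_{C_x}=\sum_{z\in Z}m(\varphi(z))\sum_{y\,:\,(y,z)\in\RR\Gamma_x}\sgn y.$$
By (a), the inner sum differs from $k\,s(z)=k\,\sigma(\varphi(z))$ by at most $5$. Each value of Lemma \ref{lemma table} has $b=2k-2$ preimages in $Z$, and $\sum_c|m(c)|\leqslant4k$. Using \eqref{eq sums}, we get
$$\br g_{C_x}\geqslant kb\sum_c\sigma(c)m(c)-20kb\geqslant kb\,(4k-24).$$
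The same computation with $m'$, for which $\sum_c|m'(c)|\leqslant6k$, gives
$$\br{g\,h_k(x)}_{C_x}\geqslant kb\,(6k-34).$$
The statement on $C_y$ follows by exchanging $x$ and $y$.
\end{proof}

\subsubsection{Using the remaining degree}

The previous form has a bounded degree in $y$. On one of the two cylinders, we can use this variable to add $k$ copies of a second plane curve.

\begin{prop}\label{prop full}
There is a form $g_x$ of degree $(2k+2,2k+6,2k-2)$ such that
$$\br{g_x}_{C_x}\geqslant14k^3-O(k^2).$$
\end{prop}

\begin{proof}
By (b), the plane $y=y_0$ is transverse to $\RR C_x$. The real part of the cylinder $C'$ over this section consists of at least $k$ disjoint tori $z=\mathrm{const}$. By Lemma \ref{lemma plane}, the form $G^\flat(x,y)$ satisfies
$$\br{G^\flat(x,y)}_{C'}\geqslant k(6k^2-8k).$$
We apply Theorem \ref{theorem gluing} to the surface $C_x$ and the plane $y=y_0$, with $h_0=h_1=1$, $g_0=yG(x,z)$ and $g_1=G^\flat(x,y)$. The resulting degree in $y$ is $2+(2k-2)+6$, and Proposition \ref{prop twisted} gives the inequality.
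\end{proof}

\subsection{Global construction}

\subsubsection{The doubling step}

\begin{prop}\label{prop step}
Let $k\geqslant4$ be even.
\begin{enumerate}
\item[(i)] There is a nonsingular real surface $X$ of cubical degree $2k+10$ such that
$$\chi(\RR X)\geqslant E(k)+22k^3-O(k^2).$$
\item[(ii)] One has $E(2k+10)\geqslant2E(k)+48k^3-O(k^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
In both cases, we start from the form $p(z)$ on $Y$ and apply Theorem \ref{theorem gluing} twice. We first glue the form $xG(y,z)$ along the plane $y=0$, which gives a form $g'$ of degree $(2,2k+8,2k)$. We then glue the form $g_x$ along the plane $x=0$, which gives a form $g$ of degree $(2k+10,2k+8,2k)$. We see $g$ as a form of cubical degree $2k+10$, which is twice the degree of $Y$, and we apply Lemma \ref{lemma double}.

\medskip

(i) We take $h_0=h_1=1$ in both gluings. Propositions \ref{prop twisted} and \ref{prop full} give
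$$\br g_Y\geqslant\br p_Y+8k^3+14k^3-O(k^2).$$
Lemma \ref{lemma double} with $h=1$ provides a surface $X$ with $\chi(\RR X)\geqslant\chi(\RR Y)+\br g_Y$, and we conclude by \eqref{eq Y}.

\medskip

(ii) We first prepare $g_x$. By Lemma \ref{lemma regular}, we can assume that it is transverse on $C_x$. By (b), the plane $y=0$ is transverse to $\RR C_x$. After adding a small generic constant, $g_x$ has simple zeros on the slice $\RR C_x\cap\{y=0\}$. Choose $r'>0$ such that all the planes $y=\mathrm{const}$ with $|y|\leqslant r'$ are transverse to $\RR Y$ and to $\RR C_x$, and such that $g_x$ has simple zeros on the corresponding slices of $\RR C_x$.

We perform the first gluing with $h_0=1$ and $h_1=h_k(y)$. We take $\eta$ so small that the roots of $h=h_k(y/\eta)$ lie in $(-r',r')$. By Proposition \ref{prop twisted},
$$J_Y(g',h)\geqslant2\br p_Y+8k^3+12k^3-O(k^2).$$
The weight $1+\sgn h$ is constant on each slice $y=\mathrm{const}$, and it is equal to $2$ for $|y|\geqslant r'$. For $|y|\leqslant r'$, the slices of $\RR Y$ have Euler characteristic $0$, and $\sgn g_x$ has integral $0$ on the slices of $\RR C_x$. Hence,
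$$\chi(\RR Y)+\br h_Y=2\chi(\RR Y)\quad\text{ and }\quad J_{C_x}(g_x,h)=2\br{g_x}_{C_x}\geqslant28k^3-O(k^2).$$
The form $h$ does not depend on $x$, is transverse on $Y$, and has simple zeros on $\RR\Gamma_x$. We can therefore perform the second gluing with $h_0=h$ and $h_1=1$. It gives
$$J_Y(g,h)\geqslant2\br p_Y+48k^3-O(k^2).$$
By Lemma \ref{lemma double} and \eqref{eq Y}, there is a nonsingular surface $X$ of cubical degree $2k+10$, on which $h$ is transverse, such that
$$\chi(\RR X)+\br h_X\geqslant2\chi(\RR Y)+2\br p_Y+48k^3-O(k^2)\geqslant2E(k)+48k^3-O(k^2).$$
As $h$ is a form of degree $2k$ in one variable with simple real roots, it is allowed in the definition of $E(2k+10)$.
\end{proof}

\subsubsection{Solving the recursion}

\begin{proof}[Proof of Theorem \ref{theorem cube}]
For $n\geqslant18$, let $k\geqslant4$ be the even integer such that $2k+10\leqslant n\leqslant2k+13$. Put $u(n)=8n^3-E(n)$. As $8n^3=64k^3+O(n^2)$, Proposition \ref{prop step}(ii) and \eqref{eq monotone} give
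$$u(n)\leqslant64k^3-2\big(8k^3-u(k)\big)-48k^3+C_1n^2=2u(k)+C_1n^2,$$
for some constant $C_1>0$. Choose $C_2\geqslant2C_1$ such that $u(n)\leqslant C_2n^2$ for $1\leqslant n<18$. Since $k\leqslant n/2$, an induction shows that this inequality holds for every $n$. This is the first claim.

Proposition \ref{prop step}(i) now provides a surface of cubical degree $2k+10$ whose real part has Euler characteristic at least
$$30k^3-O(k^2)=\tfrac{15}4n^3-O(n^2).$$
We make it generic and raise its degree to $n$, using Lemma \ref{lemma raise} with $h=1$.
\end{proof}

\subsubsection{From the cube to the simplex}

For a real polynomial $F=\sum_va_vx^{v_1}y^{v_2}z^{v_3}$, let $\mathcal Z(F)$ be its zero set in $(\RR^*)^3$. For a polytope $\theta$, let $F_\theta$ be the sum of the terms with $v\in\theta$. We use two classical results.

The first one is the patchworking theorem of Viro \cite{VirP}, see also \cite[Chapter 11]{GKZ}. Let $\nu$ be a convex piecewise affine function on the Newton polytope $\Delta$ of $F$, whose domains of linearity form a subdivision into lattice polytopes. Assume that for every face $\theta$ of the subdivision, $F_\theta$ defines a nonsingular hypersurface of $(\CC^*)^3$. Then, for small $t>0$, the polynomial
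$$F^t=\sum_va_vt^{\nu(v)}x^{v_1}y^{v_2}z^{v_3}$$
has the same property for the faces of $\Delta$, and its chart is obtained by gluing the charts of the polynomials $F_\theta$. The set $\mathcal Z(F_\theta)$ is homeomorphic to the product of $\RR^{3-\dim\theta}$ with the part of the chart lying over the relative interior of $\theta$. Therefore,
\begin{equation}\label{eq viro}
\chi\big(\mathcal Z(F^t)\big)=\sum_{\theta\not\subset\partial\Delta}(-1)^{3-\dim\theta}\chi\big(\mathcal Z(F_\theta)\big).
\end{equation}

The second one is the bound of Oleinik--Petrovsky--Thom--Milnor type: the zero set in $(\RR^*)^i$ of a polynomial of degree at most $D$ has Euler characteristic $O(D^i)$, see \cite[Chapter 7]{BPR}. In particular, removing the toric boundary from a nonsingular surface of cubical degree $n$, or of degree $d$, changes the Euler characteristic of its real part by $O(n^2)$, or by $O(d^2)$.

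\begin{proof}[Proof of Theorem \ref{theorem main}]
Let $n=\lfloor\sqrt d\rfloor$, and let $(c_v)$ be the coefficients of a generic equation of a surface of cubical degree $n$ given by Theorem \ref{theorem cube}. Let $\Delta$ be the simplex $\{v_i\geqslant0,\ v_1+v_2+v_3\leqslant d\}$. We subdivide it by the planes $v_i\in n\ZZ$. The cells are lattice polytopes. They are the domains of linearity of $\nu(v)=\nu_0(v_1)+\nu_0(v_2)+\nu_0(v_3)$, where $\nu_0$ is a convex piecewise affine function that breaks exactly at the multiples of $n$.

For an integer $i$, let $\bar\imath\in\{0,\dots,n\}$ be its distance to $2n\ZZ$. We define $F$ by
$$a_v=c_{(\bar v_1,\bar v_2,\bar v_3)}\quad\text{ for }v\in\Delta\cap\ZZ^3.$$
If $\theta$ is a full cube of the subdivision, then $F_\theta$ is the chosen equation, up to the inversion of some of the variables and the multiplication by a monomial. We perturb the coefficients of $F$ generically, so that the patchworking theorem applies. For a small enough perturbation, the topology of the surfaces attached to the full cubes does not change. The terms of \eqref{eq viro} are then as follows.
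\begin{itemize}
\item There are $\frac{d^3}{6n^3}-O(d^2/n^2)$ full cubes, each contributing at least $\frac{15}4n^3-O(n^2)$.
\item There are $O(d^2/n^2)$ other cells of dimension $3$, each contributing $O(n^3)$.
\item There are $O(d^3/n^3)$ faces of smaller dimension not contained in $\partial\Delta$. They are parallel to coordinate planes, and each contributes $O(n^2)$.
\end{itemize}
For small $t$, the polynomial $F^t$ thus defines a nonsingular real surface $X$ of degree $d$ in $\CC P^3$ such that
$$\chi(\RR X)\geqslant\frac{15}{4}\cdot\frac{d^3}{6}-O\left(\frac{d^3}{n}+d^2n\right)=\frac58\,d^3-O(d^{5/2}).$$
\end{proof}

\end{document}
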